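\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\bC}{\mathbf C}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fS}{\mathfrak S}
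\newcommand{\tB}{\mathrm B}
\newcommand{\tC}{\mathrm C}
\newcommand{\tD}{\mathrm D}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}

\title[Macdonald positivity in types B, C and D]{Macdonald positivity for symplectic and orthogonal Kostka--Foulkes polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Macdonald's $q,t$-Kostka polynomials are signed linear combinations of the Kostka--Foulkes polynomials of type A. We prove that the same combinations of Kostka--Foulkes polynomials of type B, C or D have nonnegative coefficients, with no stability assumption. The resulting two-parameter family contains every Kostka--Foulkes polynomial of classical type and every $q,t$-Kostka polynomial. To show this, we construct symplectic and orthogonal analogues of the Garsia--Haiman modules and compute their bigraded characters.
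\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha,\beta$ be dominant weights of a root system $\Phi$. The \emph{Kostka--Foulkes polynomial} $K^\Phi_{\alpha,\beta}(q)$ is Lusztig's $q$-analogue of the multiplicity of $\beta$ in the irreducible module of highest weight $\alpha$. Its coefficients are nonnegative \cite{Lu,Ka}. In type A this positivity has two celebrated refinements. The first is the charge formula of Lascoux and Sch\"utzenberger \cite{LS}. The second is Macdonald's two-parameter family $K_{\lambda,\mu}(q,t)$ \cite{Mac}. Haiman \cite{Hai} proved that it is positive by identifying it with the bigraded multiplicities in the modules introduced in \cite{GH}, and a tableau formula was recently given in \cite{GGQZ}.

Outside type A, much work has gone into the first refinement. Lecouvey \cite{Le} conjectured a symplectic charge formula, and Do{\l}\k{e}ga, Gerber and Torres \cite{DGT} proved it for one-row shapes by reducing symplectic cocyclage to type A. Lecouvey and Lenart \cite{LL} found a formula in weight zero. Choi, Kim and Lee \cite{CKL} used energy functions to treat type C, and spin weights in type B; see also \cite{GILL,Cl}. As far as we know, the second refinement has no counterpart in types B, C and D, except in a stable range discussed below.

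\begin{problem}\label{prob}
Find a natural family of polynomials in $\Z_{\ge0}[q,t]$ that specializes to the Kostka--Foulkes polynomials of types B, C and D, extends Macdonald's polynomials, and records the multiplicities in an analogue of the Garsia--Haiman modules.
\end{problem}

Our starting point is the idea, put forward in \cite{DGT}, that the other types should be controlled by type A. Set
\[
H_\mu=\sum_\nu K_{\nu,\mu}(q,t)\,s_\nu,\qquad
W_\mu=H_\mu|_{t=0}=\sum_\nu K_{\nu',\mu'}(q)\,s_\nu ,
\]
where $\nu'$ is the conjugate of $\nu$. The passage from one parameter to two is the triangular expansion
\begin{equation}\label{eq:a}
H_\mu=\sum_{\nu\ge\mu}a_{\nu,\mu}(q,t)\,W_\nu,\qquad a_{\nu,\mu}\in\Z[q,t].
\end{equation}
These coefficients have mixed signs. For instance, $H_{11}=tW_2+(1-qt)W_{11}$.

Now fix a type $\Phi\in\{\tB,\tC,\tD\}$ and an integer $N\ge2$, even if $\Phi=\tC$. Let $\cP_N$ be the set of partitions $\lambda$ with $\ell(\lambda)\le N/2$ in types B and C, and with $\lambda_1'+\lambda_2'\le N$ in type D. For $\lambda\in\cP_N$ and $m\ge\max(\lambda_1,2)$, the vector
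\[
\hat\lambda=\bigl(\tfrac N2-\lambda'_m,\dots,\tfrac N2-\lambda'_1\bigr)
\]
is a dominant weight of the root system $\Phi_m$ of rank $m$. For $\lambda\in\cP_N$ and $\ell(\mu)\le N/2$ we define
\begin{equation}\label{eq:def}
\cK^{\Phi,N}_{\lambda,\mu}(q,t)=\sum_{\nu\ge\mu}a_{\nu,\mu}(q,t)\,K^{\Phi_m}_{\hat\lambda,\hat\nu}(q).
\end{equation}
Here $m$ is any integer for which all the terms are defined, and we will see that its choice does not matter.

\begin{example}\label{ex}
Take $\Phi=\tC$, $N=m=4$, $\lambda=(1,1)$ and $\mu=(2,2)$. Then $\hat\lambda=(2,2,2,0)$, and $\hat\nu$ runs over $(2,2,0,0)$, $(2,1,1,0)$ and $(1,1,1,1)$. We get
\begin{align*}
\cK^{\tC,4}_{\lambda,\mu}(q,t)&=(1-qt)(1-q^2t)\,(q+q^3)+t(1+q)(1-q^2t)\,(2q^2+q^4)\\
&\qquad+t^2\,(q^3+q^4+2q^5+q^7)\\
&=q+q^3+q^2t+q^3t+q^3t^2 .
\end{align*}
\end{example}

\subsection{Main result and methodology}
Let $V=\C^N$ carry a nondegenerate bilinear form, alternating in type C and symmetric otherwise. In type C put $G=\mathrm{Sp}(V)$, in type D put $G=\mathrm O(V)$, and in both cases put $\bS=\C$. In type B let $\bS$ be an irreducible module over the Clifford algebra of $V$, and let $G$ be $\mathrm{Pin}(V)$ for even $N$ and $\mathrm{Spin}(V)$ for odd $N$, acting on $V$ by conjugation. Each $\lambda\in\cP_N$ labels an irreducible $G$-module $L_\lambda$, see Section~\ref{sec:howe}. We write $\mathsf n(\mu)=\sum_i(i-1)\mu_i$.

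\begin{theorem}\label{main}
Let $\mu$ be a partition of $n$ with $\ell(\mu)\le N/2$. Then
\[
\cK^{\Phi,N}_{\lambda,\mu}(q,t)\in\Z_{\ge0}[q,t]\qquad\text{for all }\lambda\in\cP_N .
\]
More precisely, $t^{\mathsf n(\mu)}\cK^{\Phi,N}_{\lambda,\mu}(q,t^{-1})$ is the bigraded multiplicity of $L_\lambda$ in the $G$-module $\cD_\mu$ defined in Section~\ref{sec:pos}. Moreover:
\begin{enumerate}
\item[(a)] $\cK^{\Phi,N}_{\lambda,\mu}(q,0)=K^{\Phi_m}_{\hat\lambda,\hat\mu}(q)$ for $m\ge\max(\lambda_1,\mu_1,2)$, and every nonzero Kostka--Foulkes polynomial of type $\Phi$ arises in this way;
\item[(b)] $\cK^{\Phi,N}_{\lambda,\mu}(q,t)=K_{\lambda,\mu}(q,t)$ if $|\lambda|=n$;
\item[(c)] $\cK^{\Phi,N}_{\lambda,\mu}(1,1)$ is the multiplicity of $L_\lambda$ in $\bS\otimes V^{\otimes n}$.
\end{enumerate}
\end{theorem}

Thus $\cD_\mu\cong\bS\otimes V^{\otimes n}$ once the grading is forgotten, which is the analogue of the $n!$ theorem. In type C we also show that $\cK^{\tC,N}_{\lambda,\mu}$ increases coefficientwise with $N$ (Corollary~\ref{mono}).

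We study \eqref{eq:def} through a skewing operator on symmetric functions. Such operators were introduced by Shimozono and Zabrocki \cite{SZ} to deform universal characters, and were related to stable Kostka--Foulkes polynomials in \cite{LSh}. For $N\ge2n$ our construction is essentially theirs. In that range positivity follows from Haiman's theorem and the Littlewood--Richardson rule, as in \eqref{eq:stable}. For smaller $N$ the operator does not preserve positivity. In Example~\ref{ex}, for instance,
\[
\cK^{\tC,4}_{11,\mu}=q\,(K_{22,\mu}+K_{211,\mu}+K_{1111,\mu})-K_{1111,\mu}.
\]
So the Schur positivity of $H_\mu$ is not enough.

We use the syzygies of the Garsia--Haiman module instead. The skewing operator is the Euler characteristic of a Lie algebra homology complex, and we prove that this complex is acyclic on every module whose syzygies involve only partitions with at most $N/2$ rows. This comes down to showing that an explicit family of quadrics is a regular sequence.

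Several ingredients have precedents. Lemma~\ref{lem:GH} is Haiman's argument \cite{Hai} for the triangularity of the Garsia--Haiman character. Our complex is modelled on the cohomological description of $q$-weight multiplicities \cite{Bry,Bro} and on Littlewood complexes \cite{SSW}. Howe duality is applied to Kostka--Foulkes polynomials in \cite{CKL,GILL}. The condition on $\ell(\mu)$ is, up to conjugation, the one in the refined Macdonald positivity conjecture of \cite{LLM}, which Syu Kato \cite{SKa} treats by homological methods.

Our proof is algebraic. It does not give a tableau statistic for $\cK^{\Phi,N}_{\lambda,\mu}(q,t)$, and it does not address Lecouvey's conjecture.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the known results that we use. In Section~\ref{sec:transfer} we rewrite \eqref{eq:def} in terms of the skewing operator and prove (a)--(c). In Section~\ref{sec:complex} we build the complex, state its acyclicity as Theorem~\ref{crucial}, and deduce Theorem~\ref{main}. The proof of Theorem~\ref{crucial} is given separately, in Section~\ref{sec:proof}.

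\section{Preliminaries}\label{sec:prelim}

\subsection{Symmetric functions}
We follow \cite{Mac}. We write $\omega$ for the usual involution, and $f^\perp$ for the adjoint of multiplication by $f$ with respect to the Hall scalar product. The irreducible $\fS_n$-modules are denoted $S^\nu$, and $\cF(M)$ is the Frobenius series of a bigraded $\fS_n$-module $M$.

By \cite[VI.8]{Mac}, $H_\mu$ specializes to $h_1^n$ at $q=t=1$, and $H_\mu[(1-q)X]$ lies in the span of the $s_\nu$ with $\nu\ge\mu$. The latter property passes to $W_\mu$. Since the $W_\nu$ are unitriangular over $\Z[q]$ in the Schur basis, this gives \eqref{eq:a}. Note that $\nu\ge\mu$ implies $\ell(\nu)\le\ell(\mu)$.

For variables $u=(u_1,\dots,u_m)$ put
\[
E(u)=\prod_{i=1}^m\sum_{k\ge0}u_i^ke_k=\sum_\nu s_{\nu'}(u)\,s_\nu .
\]
Then $f^\perp E(u)=(\omega f)(u)\,E(u)$. Since $\omega W_\nu$ is the modified Hall--Littlewood function $Q'_{\nu'}$, the raising operator formula reads
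\begin{equation}\label{eq:raise}
W_\nu=[u^{\nu'}]\;E(u)\prod_{i<j}\frac{1-u_j/u_i}{1-q\,u_j/u_i}\qquad(m\ge\nu_1).
\end{equation}

\subsection{Garsia--Haiman modules}
Let $\mu\vdash n$, and list the pairs $(i,j)$ with $0\le j<\ell(\mu)$ and $0\le i<\mu_{j+1}$ as $(i_1,j_1),\dots,(i_n,j_n)$. The module $D_\mu\subset\C[x_1,y_1,\dots,x_n,y_n]$ is the span of all partial derivatives of $\det(x_a^{i_b}y_a^{j_b})_{a,b}$. The variables $q$ and $t$ record the degrees in $x$ and $y$. The graded dual of $D_\mu$ is a quotient $R_\mu$ of the polynomial ring, in which multiplication by $x_a$ is dual to $\partial/\partial x_a$ and $y_a^{\ell(\mu)}=0$.

Let $(\mathcal O,\mathfrak m)$ be the regular local ring of the Hilbert scheme of $n$ points in $\C^2$ at the monomial ideal of $\mu$. Let $\mathcal R$ be the local ring of the isospectral Hilbert scheme at the unique point above it. The group $\fS_n$ acts $\mathcal O$-linearly on $\mathcal R$.

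\begin{theorem}[{Haiman \cite[\S3]{Hai}}]\label{haiman}
The $\mathcal O$-module $\mathcal R$ is free of finite rank, we have $\mathcal R/\mathfrak m\mathcal R=R_\mu$, and $x_1,\dots,x_n$ is a regular sequence on $\mathcal R$. Furthermore, $\cF(D_\mu)=t^{\mathsf n(\mu)}H_\mu(q,t^{-1})$.
\end{theorem}

\subsection{Howe duality}\label{sec:howe}
Let $\chi_\alpha$ denote the Weyl characters of $\Phi_m$, written in the variables $e^{\varepsilon_i}=u_{m+1-i}^{-1}$. For a symmetric function $f$, let $f[V]$ be its image under the ring homomorphism that sends $e_k$ to the class of $\Lambda^kV$ in the representation ring of $G$.

Skew Howe duality \cite{Has,Howe} decomposes $\bS\otimes\Lambda(V\otimes\C^m)$. It provides pairwise nonisomorphic irreducible $G$-modules $L_\lambda$, for $\lambda\in\cP_N$, such that for all $m\ge 2$
\begin{equation}\label{eq:howe}
[\bS]\cdot E(u)[V]=(u_1\cdots u_m)^{N/2}\sum_{\lambda\in\cP_N,\ \lambda_1\le m}\chi_{\hat\lambda}\,[L_\lambda].
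\end{equation}
In types C and D, the $L_\lambda$ are the usual irreducible modules of traceless tensors.

\section{Kostka--Foulkes polynomials and the transfer map}\label{sec:transfer}

\subsection{Kostka--Foulkes polynomials}
Lusztig's definition can be written as
\begin{equation}\label{eq:KF}
K^{\Phi_m}_{\alpha,\beta}(q)=[e^\beta]\;\chi_\alpha\prod_{\gamma>0}\frac{1-e^{-\gamma}}{1-q\,e^{-\gamma}},
\end{equation}
where $\gamma$ runs over the positive roots. In our variables, the monomials $e^{-\gamma}$ are the $u_j/u_i$ and $u_iu_j$ with $i<j$, together with the $u_i^2$ in type C and the $u_i$ in type B.

\subsection{The transfer map}
Consider the symmetric series
\[
\Gamma_\tC=\prod_{i<j}\frac{1-x_ix_j}{1-qx_ix_j},\qquad
\Gamma_\tD=\prod_{i\le j}\frac{1-x_ix_j}{1-qx_ix_j},\qquad
\Gamma_\tB=\Gamma_\tD\prod_i\frac{1+qx_i}{1+x_i},
\]
and define
\[
\Theta(f)=[\bS]\cdot(\Gamma_\Phi^\perp f)[V].
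\]

\begin{proposition}\label{prop:transfer}
If $\ell(\mu)\le N/2$ and $m\ge\max(\mu_1,2)$, then
\[
\Theta(W_\mu)=\sum_{\lambda\in\cP_N,\ \lambda_1\le m}K^{\Phi_m}_{\hat\lambda,\hat\mu}(q)\,[L_\lambda].
\]
Consequently \eqref{eq:def} does not depend on $m$, and
\begin{equation}\label{eq:ThetaH}
\Theta(H_\mu)=\sum_{\lambda\in\cP_N}\cK^{\Phi,N}_{\lambda,\mu}(q,t)\,[L_\lambda].
\end{equation}
\end{proposition}

\begin{proof}
The involution $\omega$ exchanges $\prod_{i<j}(1-cx_ix_j)$ with $\prod_{i\le j}(1-cx_ix_j)$, and it exchanges $\prod_i(1+cx_i)$ with $\prod_i(1-cx_i)^{-1}$. Hence $(\omega\Gamma_\Phi)(u)$ is the product of the factors of \eqref{eq:KF} for which $e^{-\gamma}$ is not of the form $u_j/u_i$. Applying $\Theta$ to \eqref{eq:raise} therefore gives
\[
\Theta(W_\mu)=[u^{\mu'}]\;[\bS]\cdot E(u)[V]\prod_{\gamma>0}\frac{1-e^{-\gamma}}{1-q\,e^{-\gamma}} .
\]
Substitute \eqref{eq:howe} and use $u^{\mu'}(u_1\cdots u_m)^{-N/2}=e^{\hat\mu}$. This proves the first claim, and the rest follows from \eqref{eq:a}.
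\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)--(c)]
The formula in (a) is the first claim of Proposition~\ref{prop:transfer}. Now let $\beta\le\alpha$ be dominant weights of $\Phi_m$. In type D we may assume $\beta_m\ge0$, by applying the diagram automorphism. Choose $N\ge2$ with $N/2-\alpha_1\in\Z_{\ge0}$. Then $\alpha=\hat\lambda$ and $\beta=\hat\mu$ for some $\lambda\in\cP_N$ and some $\mu$ with $\ell(\mu)\le N/2$. This completes (a).

The part of lowest degree in $(u_1\cdots u_m)^{N/2}\chi_{\hat\lambda}$ is the character $s_{\lambda'}(u)$ of the $\mathfrak{gl}_m$-module generated by the highest weight vector. By \eqref{eq:howe}, the multiplicity of $[L_\lambda]$ in $[\bS]\cdot s_\nu[V]$ is therefore $\delta_{\lambda,\nu}$ whenever $|\nu|\le|\lambda|$. Since $\Gamma_\Phi$ has constant term $1$, we obtain (b).

Finally, $\Gamma_\Phi=1$ and $H_\mu=h_1^n$ at $q=t=1$, which gives (c).
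\end{proof}

\begin{remark}
The condition on $\ell(\mu)$ cannot be dropped. For $\Phi=\tC$ and $N=2$, the coefficient of $[L_{(2)}]$ in $\Theta(W_{22})$ is $q^2-q$.
\end{remark}

\section{The symplectic and orthogonal Garsia--Haiman modules}\label{sec:complex}

\subsection{A Lie algebra homology complex}
Let $U$ be a vector space with an endomorphism $\partial$. Put
\[
\fn=\Lambda^2U\ \ (\text{type C}),\qquad
\fn=\Sym^2U\ \ (\text{type D}),\qquad
\fn=U\oplus\Sym^2U\ \ (\text{type B}).
\]
In types C and D we regard $\fn$ as an abelian Lie algebra. In type B it is a Lie superalgebra with odd part $U$, central even part $\Sym^2U$, and bracket $[u,u']=2uu'$. Symmetric and exterior powers of $\fn$ are taken in the super sense. In every type, $\partial$ induces a derivation of $\fn$.

We need two $\fn$-modules. The first is
\[
F=\bS\otimes\Sym(V\otimes U).
\]
Let $(v_k)$ and $(v^k)$ be dual bases of $V$. The element $u\wedge u'$ or $uu'$ of $\fn$ acts on $F$ as multiplication by
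\[
Q(u,u')=\sum_k(v_k\otimes u)(v^k\otimes u').
\]
In type B we give $F$ the parity of the polynomial degree, and $u\in U$ acts by $\sum_k v_k\otimes(v^k\otimes u)$. Here the first factor is Clifford multiplication, normalized by $v^2=\langle v,v\rangle$. The operators attached to $u$ and $u'$ have anticommutator $2Q(u,u')$, as required. In every type the action of $\fn$ commutes with $G$.

The second module is $\Sym(\fn)$, with the action
\begin{equation}\label{eq:action}
\xi\cdot f=\operatorname{ad}_\xi(f)+(\partial\xi)f .
\end{equation}
This is a representation because $\partial[\xi,\eta]=[\partial\xi,\eta]+[\xi,\partial\eta]$.

Let $C(U)$ be the Chevalley--Eilenberg complex computing $H_*(\fn,\Sym(\fn)\otimes F)$, so that
\[
C_j(U)=\Lambda^j(\fn)\otimes\Sym(\fn)\otimes F .
\]
It is a complex of $G$-modules, and it is functorial for linear maps that commute with $\partial$.

\subsection{Extension to modules}
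Put $\C[\boldsymbol\partial]=\C[\partial_1,\dots,\partial_n]$ and $A_n=\C[\boldsymbol\partial]\rtimes\fS_n$. We now replace the $A_n$-module $U^{\otimes n}$ by an arbitrary one.

Each term of $C(U)$ is a sum of Schur functors of $U$, so
\[
C_j(U)=\bigoplus_{n\ge0}(U^{\otimes n}\otimes Z_{j,n})_{\fS_n}
\]
for finite-dimensional $\fS_n\times G$-modules $Z_{j,n}$, with $Z_{j,n}=0$ for $j>n$. We grade $Z_{j,n}$ by the degree in $\Sym(\fn)$. The Cauchy identity and the definition of $\Gamma_\Phi$ give
\begin{equation}\label{eq:Z}
\sum_{j,n}(-1)^j\,\cF(Z_{j,n})=[\bS]\cdot\Gamma_\Phi\sum_\nu s_\nu[V]\,s_\nu ,
\end{equation}
where $\cF$ now also records the class in the representation ring of $G$.

Take for $U$ the free module $\C[\partial]^{\oplus n}$. The part of $C(U)$ that has degree one in each of the $n$ summands is a subcomplex $\mathbf Z$ with terms $\C[\boldsymbol\partial]\otimes Z_{j,n}$. By functoriality, it is a complex of $A_n$-modules. For an $A_n$-module $M$ we define
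\[
\bC(M)=(M\otimes_{\C[\boldsymbol\partial]}\mathbf Z)_{\fS_n},
\qquad\text{so that}\qquad
\bC_j(M)=(M\otimes Z_{j,n})_{\fS_n}.
\]

\begin{lemma}\label{lem:basic}
The following properties hold.
\begin{enumerate}
\item The functor $M\mapsto\bC(M)$ is exact.
\item For every $(U,\partial)$, the complex $\bC(U^{\otimes n})$ is the part of $C(U)$ of degree $n$ in $U$.
\item Let $M$ be finite-dimensional and bigraded, with each $\partial_i$ of bidegree $(-1,0)$. Then $\bC(M)$ is a complex of bigraded $G$-modules, and its Euler characteristic is $\Theta(\cF(M))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear from the formula for $\bC_j(M)$.

For (2), the terms of the two complexes agree by construction. Any $n$ vectors of $U$ define a $\C[\partial]$-linear map $\C[\partial]^{\oplus n}\to U$, so the differentials agree by functoriality.

For (3), place the degree $k$ part of $Z_{j,n}$ in bidegree $(k,0)$. By \eqref{eq:action}, the differential is the sum of two maps. One preserves $k$ and does not involve $\partial$. The other raises $k$ by one and is linear in $\partial$. Both preserve the total bidegree. The Euler characteristic is the scalar product of $\cF(M)$ with \eqref{eq:Z}, which is $\Theta(\cF(M))$.
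\end{proof}

\begin{example}
In type C, the space $\bC_0(M)$ is spanned, modulo the action of $\fS_n$, by pairs of a vector $f\in M$ and a diagram on $n$ dots. In such a diagram, some dots are joined in pairs by oriented arcs and the others carry vectors of $V$. Reversing an arc changes the sign. To obtain $H_0(\bC(M))$ one imposes a single kind of relation. Up to sign, placing the invariant tensor on the dots $i,j$ is the same as joining them by an arc and replacing $f$ by $(\partial_i+\partial_j)f$.
\end{example}

\subsection{Bounded modules}
For $\nu\vdash n$, let $I_\nu$ be the $A_n$-module $\C[x_1,\dots,x_n]\otimes S^\nu$, on which $\partial_i$ acts as $\partial/\partial x_i$.

\begin{definition}
An $A_n$-module $M$ is \emph{$r$-bounded} if there is an exact sequence
\[
0\to M\to I^0\to\dots\to I^d\to0
\]
in which each $I^k$ is a finite direct sum of modules $I_\nu$ with $\ell(\nu)\le r$.
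\end{definition}

\begin{lemma}\label{lem:GH}
The module $D_\mu$, with $\partial_i=\partial/\partial x_i$, is $\ell(\mu)$-bounded.
\end{lemma}

\begin{proof}
The ring $R_\mu$ has a finite $\fS_n$-equivariant minimal graded free resolution over $\C[x]=\C[x_1,\dots,x_n]$, with terms $\C[x]\otimes T_k$, where $T_k=\Tor_k^{\C[x]}(R_\mu,\C)$. Its graded dual is a resolution of $D_\mu$ by sums of modules $I_\nu$. So it suffices to show that $S^\nu$ does not occur in $T_k$ when $\ell(\nu)>\ell(\mu)$.

Let $w$ be a regular system of parameters of $\mathcal O$. By Theorem~\ref{haiman}, both $w$ and $x$ are regular sequences on $\mathcal R$. Computing the Koszul homology of $(w,x)$ on $\mathcal R$ in the two possible orders gives
\[
T_k\cong H_k(w;\mathcal R/x\mathcal R).
\]
The group $\fS_n$ fixes $w$. Hence, if $S^\nu$ occurs in $T_k$, it occurs in $\mathcal R/x\mathcal R$, and by Nakayama's lemma it occurs in $R_\mu/xR_\mu$. The last space is a quotient of $(\C[y]/y^{\ell(\mu)})^{\otimes n}$. By Schur--Weyl duality, $\ell(\nu)\le\ell(\mu)$.
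\end{proof}

We can now state the key result. Its proof is deferred to Section~\ref{sec:proof}.

\begin{theorem}\label{crucial}
If $M$ is $r$-bounded and $2r\le N$, then $H_j(\bC(M))=0$ for all $j>0$.
\end{theorem}

\subsection{Positivity}\label{sec:pos}
We define the bigraded $G$-module
\[
\cD_\mu=H_0(\bC(D_\mu)).
\]

\begin{proof}[End of the proof of Theorem~\ref{main}]
By Lemma~\ref{lem:GH} and Theorem~\ref{crucial}, the complex $\bC(D_\mu)$ has no higher homology. Lemma~\ref{lem:basic}(3) then gives $\ch\cD_\mu=\Theta(\cF(D_\mu))$. The map $\Theta$ does not involve $t$, so Theorem~\ref{haiman} and \eqref{eq:ThetaH} yield
\[
\ch\cD_\mu=\sum_{\lambda\in\cP_N}t^{\mathsf n(\mu)}\,\cK^{\Phi,N}_{\lambda,\mu}(q,t^{-1})\,[L_\lambda].
\]
In particular, the polynomials $\cK^{\Phi,N}_{\lambda,\mu}(q,t)$ have nonnegative coefficients.
\end{proof}

\begin{corollary}\label{mono}
Let $\Phi=\tC$ and $\ell(\lambda),\ell(\mu)\le N/2$. Then $\cK^{\tC,N+2}_{\lambda,\mu}-\cK^{\tC,N}_{\lambda,\mu}\in\Z_{\ge0}[q,t]$. For $N\ge2|\mu|$ we have
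\begin{equation}\label{eq:stable}
\cK^{\tC,N}_{\lambda,\mu}(q,t)=\sum_{\nu,\delta}q^{|\delta|/2}\,c^\nu_{\lambda,\delta}\,K_{\nu,\mu}(q,t),
\end{equation}
where $\delta$ runs over the partitions whose columns all have even length.
\end{corollary}

\begin{proof}
Let $F^N_\lambda\subset F$ be the space of $G$-highest weight vectors of weight $\lambda$. Using it in place of $F$ in the construction of $\bC$ gives the multiplicity space of $L_\lambda$ in $\bC$. By classical invariant theory \cite{Howe}, $F^N_\lambda$ is generated over $\fn$ by its part of degree $|\lambda|$. That part is spanned by products of minors in the first $\ell(\lambda)$ vectors of a symplectic basis, and it does not depend on $N$.

Setting the last hyperbolic pair of $\C^{N+2}$ to zero therefore defines a surjection of $\fn$-modules $F^{N+2}_\lambda\to F^N_\lambda$, natural in $U$. It induces a bigraded surjection between the multiplicity spaces in $\bC_0(D_\mu)$, and hence between those in $H_0$. This proves the inequality.

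Formula \eqref{eq:stable} follows from \eqref{eq:ThetaH} and two identities of Littlewood. These are $\prod_{i<j}(1-qx_ix_j)^{-1}=\sum_\delta q^{|\delta|/2}s_\delta$, and $\bigl(\prod_{i<j}(1-x_ix_j)^\perp s_\kappa\bigr)[V]=[L_\kappa]$ for $\ell(\kappa)\le N/2$.
\end{proof}

\section{Proof of Theorem~\ref{crucial}}\label{sec:proof}

Throughout this section $2r\le N$, and $U=\C^r\otimes\C[x]$ with $\partial=d/dx$. We will show that
\begin{equation}\label{eq:goal}
H_j(C(U))=0\qquad\text{for all }j>0 .
\end{equation}

This implies the theorem. Indeed, by Schur--Weyl duality every $I_\nu$ with $\ell(\nu)\le r$ is a direct summand of $U^{\otimes n}$. So \eqref{eq:goal} and Lemma~\ref{lem:basic}(2) show that $\bC(I_\nu)$ has no higher homology. For an $r$-bounded module $M$, Lemma~\ref{lem:basic}(1) gives exact sequences
\[
H_{j+1}(\bC(I^0/M))\to H_j(\bC(M))\to H_j(\bC(I^0)),
\]
and we conclude by induction on the length $d$ of the resolution.

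\medskip\noindent\textbf{Step 1: reduction to the kernel of $\partial$.}
On $U\otimes U=\C^r\otimes\C^r\otimes\C[x_1,x_2]$, the derivation $\partial$ acts as $\partial_1+\partial_2$. This operator is surjective and commutes with the flip. It is also surjective on $U$, so $\partial$ is surjective on $\fn$. Let $\fa\subset\fn$ be its kernel, which is a subalgebra.

By \eqref{eq:action}, $\fa$ annihilates $1\in\Sym(\fn)$. We thus get a map of $\fn$-modules
\[
\cU(\fn)\otimes_{\cU(\fa)}\C\longrightarrow\Sym(\fn).
\]
Filter the source by the Poincar\'e--Birkhoff--Witt degree and the target by the polynomial degree. The associated graded map $\Sym(\fn/\fa)\to\Sym(\fn)$ is induced by $\partial$, so it is an isomorphism. Therefore $\Sym(\fn)\otimes F\cong\cU(\fn)\otimes_{\cU(\fa)}F$, and Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
H_*(C(U))\cong H_*(\fa,F).
\end{equation}

We now describe $\fa$. Let $\mathsf e_1,\dots,\mathsf e_r$ be the standard basis of $\C^r$ and put $u_a(z)=\mathsf e_a\otimes e^{zx}$. The coefficients of these series in $z$ form a basis of $U$. The kernel of $\partial_1+\partial_2$ on $U\otimes U$ has as a basis the elements
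\[
[z^k]\;u_a(z)\otimes u_b(-z)=\mathsf e_a\otimes\mathsf e_b\otimes\frac{(x_1-x_2)^k}{k!}.
\]
Put $\epsilon=-1$ in type C and $\epsilon=1$ otherwise. Then the even part $\fz$ of $\fa$ has a basis indexed by the triples $(a,b,k)$ with $k\ge0$ and
\begin{equation}\label{eq:triples}
a<b,\qquad\text{or}\qquad a=b\ \text{ and }\ (-1)^k=\epsilon .
\end{equation}
The basis element indexed by $(a,b,k)$ acts on $F$ as multiplication by the quadric
\[
Q_{a,b,k}=[z^k]\;Q\bigl(u_a(z),u_b(-z)\bigr).
\]
In types C and D we have $\fa=\fz$. In type B we have $\fa=E\oplus\fz$, where $E=\C^r\otimes1\subset U$.

\medskip\noindent\textbf{Step 2: a regular sequence.}
The idea of degenerating to quadrics in disjoint variables is similar to the one used in \cite{AA}.

\begin{lemma}\label{lem:reg}
Any finite subset of the quadrics $Q_{a,b,k}$, with $(a,b,k)$ as in \eqref{eq:triples}, is a regular sequence in $\Sym(V\otimes U)$.
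\end{lemma}

\begin{proof}
It suffices to treat the quadrics with $k<L$, for an arbitrary $L$. They involve only finitely many variables. Since $N\ge2r$, we can write $V$ as the orthogonal sum of $r$ hyperbolic planes and a subspace $V'$, in such a way that the invariant tensor is
\[
\sum_{c=0}^{r-1}(p_c\otimes\bar p_c+\epsilon\,\bar p_c\otimes p_c)+\tau,\qquad\tau\in V'\otimes V'.
\]
Put $p_{a,c}(z)=p_c\otimes u_a(z)$ and $\bar p_{a,c}(z)=\bar p_c\otimes u_a(z)$. The coefficients of these series are independent variables, and
\[
Q\bigl(u_a(z),u_b(-z)\bigr)=\sum_{c=0}^{r-1}\Bigl(p_{a,c}(z)\,\bar p_{b,c}(-z)+\epsilon\,\bar p_{a,c}(z)\,p_{b,c}(-z)\Bigr)+(\text{terms from }V').
\]

Give every coefficient of $p_{a,c}$ the weight $-c^2-4ac$, and every coefficient of $\bar p_{a,c}$ the weight $-c^2+4ac$. Give the variables from $V'\otimes U$ the weight $-1$. Let $a\le b$ and $s=b-a$, so that $0\le s\le r-1$. The two products in the $c$-th summand have weights
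\[
2s^2-2(c-s)^2\qquad\text{and}\qquad-2c^2-4sc .
\]
If $a<b$, the largest weight is attained only by the first product with $c=s$. If $a=b$, it is attained exactly by the two products with $c=0$. These two are exchanged by $z\mapsto-z$, up to the factor $\epsilon$, so their coefficients of $z^k$ are equal when $(-1)^k=\epsilon$. In both cases the initial form of $Q_{a,b,k}$ is a nonzero multiple of
\begin{equation}\label{eq:initial}
[z^k]\;p_{a,b-a}(z)\,\bar p_{b,b-a}(-z).
\end{equation}

Different pairs $(a,b)$ involve disjoint sets of variables in \eqref{eq:initial}. For a fixed pair, the $L$ forms with $k<L$ vanish exactly when the orders of the two series add up to at least $L$. This locus is a finite union of linear subspaces of codimension $L$. Hence the forms \eqref{eq:initial} with $a\le b$ and $k<L$ are a regular sequence, and so is any subset of them.

A homogeneous ideal has the same codimension as its initial ideal. So the ideal generated by our quadrics has codimension equal to their number, which proves the lemma.
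\end{proof}

The homology of an abelian Lie algebra is Koszul homology, and it commutes with direct limits. Lemma~\ref{lem:reg} therefore shows that
\begin{equation}\label{eq:koszul}
H_j(\fz',F)=0\qquad(j>0)
\end{equation}
for every subspace $\fz'\subset\fz$ spanned by a subset of our basis. In types C and D, taking $\fz'=\fz$ and using \eqref{eq:shapiro} proves \eqref{eq:goal}.

\medskip\noindent\textbf{Step 3: the odd part in type B.}
The basis elements of $\fz$ with $k=0$ span $\Sym^2E$. Let $\fz'$ be the span of those with $k>0$, and put $\fa_0=E\oplus\Sym^2E$. Both $\fz$ and $\fz'$ are central in $\fa$. We have $\fa/\fz'\cong\fa_0$, and the enveloping algebra of $\fa/\fz$ is the exterior algebra $\Lambda E$. By \eqref{eq:koszul}, the Hochschild--Serre spectral sequences for $\fz$ and for $\fz'$ both degenerate. They give
\begin{equation}\label{eq:two}
\Tor^{\Lambda E}_*(\C,F/\fz F)\;\cong\;H_*(\fa,F)\;\cong\;H_*(\fa_0,F/\fz'F).
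\end{equation}

The cochain complex of $\fa_0$ with trivial coefficients is the Koszul complex of a basis of all quadrics in the polynomial ring $\Sym(E^*)$. Its cohomology is finitely generated over this ring and is killed by every quadric, so it is finite-dimensional. Hence the trivial module has a finite free resolution over the connected graded algebra $\cU(\fa_0)$. It follows that the groups \eqref{eq:two} vanish in all large degrees.

The graded $\Lambda E$-module $F/\fz F$ is bounded below, so its minimal free resolution is therefore finite. Since $\Lambda E$ is finite-dimensional and self-injective, a module of finite projective dimension over it is projective. Thus the groups \eqref{eq:two} vanish in all positive degrees. Together with \eqref{eq:shapiro}, this proves \eqref{eq:goal} in type B and completes the proof of Theorem~\ref{crucial}. \qed

\end{document}
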